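\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Aut}{\mathop{\rm Aut}\nolimits}
\newcommand{\Sing}{\mathop{\rm Sing}\nolimits}

\begin{document}

\begin{center}
\large\bf Automorphisms of complements to hypersurfaces\\
with ordinary singularities
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.5cm}

\begin{quote}
\small Let $S\subset\PP^M$, $M\geqslant 3$, be a singular hypersurface of degree $m$, all of whose singularities are ordinary multiple points. We show that all biregular automorphisms of $\PP^M\setminus S$ are projective if and only if $m\geqslant 4$ and $S$ is not a cone. For hypersurfaces with one singular point, of multiplicity $m-1$, this replaces Pukhlikov's bound $m\geqslant M+1$ by the optimal one, which does not depend on the dimension.

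Bibliography: 15 titles.
\end{quote}\vspace{0.7cm}

{\bf 1. Statement of the main result.} We work over $\CC$ and write $\PP=\PP^M$, where $M\geqslant 3$. A singular point of a hypersurface $S\subset\PP$ is {\it ordinary} if its projectivised tangent cone is non-singular. The stabilizer of $S$ in $\Aut\PP$ is denoted by $\Aut(\PP)_S$.\vspace{0.1cm}

{\bf Theorem 1.} {\it Let $S\subset\PP$ be a singular hypersurface of degree $m$, all of whose singular points are ordinary. The equality
$$
\Aut(\PP\setminus S)=\Aut(\PP)_S
$$
holds if and only if $m\geqslant 4$ and $S$ is not a cone. In that case the group is finite. It is trivial for a Zariski general hypersurface of degree $m\geqslant 4$ with a point of multiplicity $m-1$.}\vspace{0.1cm}

Pukhlikov \cite{P18} proved the equality when $m\geqslant M+1$ and $S$ has exactly one singular point, which is ordinary of multiplicity $m-1$. Theorem 1 adds the whole Fano range $4\leqslant m\leqslant M$, and it allows any number of singular points, of any multiplicities.

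We deduce Theorem 1 from a statement about isomorphisms, in which some non-isolated singularities are allowed too. Let $S=\{F=0\}$ have multiplicity $\mu=\mu_P$ along a linear subspace $P$. Homogeneous coordinates $x=(x_0,\dots,x_M)=(x_\parallel,x_\perp)$ are {\it adapted} to $P$ if $P=\{x_\perp=0\}$. In such coordinates
$$
F=q_P(x_\parallel,x_\perp)+(\mbox{terms of degree $>\mu$ in }x_\perp),
$$
where $q_P$ has bidegree $(m-\mu,\mu)$. We call $S$ {\it ordinary along} $P$ if $q_P=0$ is a non-singular divisor in $P\times\PP^{M-1-\dim P}$. For a point this is the previous definition.

An irreducible hypersurface $S$ of degree $m\geqslant 4$ is {\it admissible} if $\Sing S$ is a finite disjoint union of linear subspaces $P$, along each of which $S$ is ordinary, and
$$
\mu_P\leqslant m-1\ \mbox{ if }\dim P=0,\qquad \mu_P\leqslant m-3\ \mbox{ if }\dim P>0.
$$
A $\CC$-algebra is {\it rigid} if it has no non-zero locally nilpotent derivation.\vspace{0.1cm}

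{\bf Theorem 2.} {\it Let $S$ be admissible, $S'\subset\PP$ a reduced hypersurface and $\chi\colon\PP\setminus S\to\PP\setminus S'$ an isomorphism. Assume one of the following:

{\rm (i)} $S'$ is admissible or, more generally, its homogeneous coordinate ring is rigid;

{\rm (ii)} $m\geqslant M+1$, and $\mu_P\leqslant m-1-\dim P$ for every component $P$ of $\Sing S$.

\noindent Then $\chi$ extends to an automorphism of $\PP$ taking $S$ to $S'$.}\vspace{0.1cm}

For isolated singularities the second inequality in (ii) is automatic. We do not know whether the assumption on $S'$ can be dropped when $m\leqslant M$. The words ``more generally'' in (i) are justified by the next theorem, which is the main step.\vspace{0.1cm}

{\bf Theorem 3.} {\it The homogeneous coordinate ring of an admissible hypersurface is rigid.}\vspace{0.1cm}

Sec. 2 reviews earlier work and gives the examples which show that Theorem 1 is sharp. In Sec. 3 and 4 we derive Theorem 2 from Theorem 3. In Sec. 5 we attach to a locally nilpotent derivation a subvariety of a space of loops. In Sec. 6 we compute a cobordism invariant of that subvariety, and in Sec. 7 we show that its value is impossible, which proves Theorem 3. Theorem 1 is proved in Sec. 8.\vspace{0.3cm}


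{\bf 2. Earlier results and examples.} If $S$ is irreducible and not birationally ruled, then all automorphisms of $\PP\setminus S$ are projective \cite[Proposition 1]{P18}. So the problem concerns ruled hypersurfaces, for instance the rational ones with a point of multiplicity $m-1$. The proof in \cite{P18} resolves a maximal singularity of a Cremona transformation. It needs $m\geqslant M+1$ both to exclude centres at non-singular points of $S$ and to ensure that the projectivised tangent cone is not rationally connected.

In \cite[Remark 1.1]{P24} Pukhlikov observes that in this range $S'$ may be arbitrary. That paper also treats a second family.\vspace{0.1cm}

{\bf Example 1.} The hypersurfaces of \cite{P24} have degree $2\mu+1$ in $\PP^{2e+1}$. They are singular along two disjoint $e$-planes, and ordinary of multiplicity $\mu\geqslant e+1$ along each. Part (ii) of Theorem 2 contains the isomorphism theorems of both \cite{P18} and \cite{P24}. Part (i) shows that for this family all automorphisms of the complement are projective as soon as $\mu\geqslant 2$.\vspace{0.1cm}

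In the Fano range, Cheltsov, Dubouloz and Park \cite{CDP} gave the sufficient condition $\alpha(S)\geqslant 1$ on the $\alpha$-invariant. It cannot hold for $m<M$, since $\alpha(S)\leqslant 1/(M+1-m)$. Complements of singular cubic surfaces have non-projective automorphisms, see \cite{CDP,BPS}; in \cite{P18} the first examples are attributed to Blanc and Lamy. Non-isomorphic hypersurfaces with isomorphic complements are constructed in \cite{BPS}. The following standard construction provides all the examples we need.\vspace{0.1cm}

{\bf Proposition 1.} {\it Let $F=x_0g+f$ be an irreducible form of degree $m\geqslant 2$, where $f,g\in\CC[x_1,\dots,x_M]$. If $g$ is annihilated by a non-zero linear locally nilpotent derivation $D_0$ of $\CC[x_1,\dots,x_M]$, then $\PP\setminus\{F=0\}$ has a non-projective automorphism.}\vspace{0.1cm}

{\bf Proof.} If $g=0$, take $x_0\mapsto x_0+x_1^{m+1}/F$. Let $g\neq 0$, and choose the coordinates so that $D_0x_2=x_1$, $D_0x_1=0$. The derivation
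$$
D=gD_0-(D_0f)\,\partial/\partial x_0
$$
is locally nilpotent and annihilates $F$ and $x_1$. Hence $(x_1/F)D$ is a locally nilpotent derivation of degree 0 of $\CC[x][1/F]$. Its exponential sends $x_2/x_1$ to $x_2/x_1+x_1g/F$. This function has a pole along $\{F=0\}$, so it is not a ratio of linear forms. Q.E.D.\vspace{0.1cm}

{\bf Example 2.} Proposition 1 applies to irreducible cones, where $g=0$. It applies to cubics with an ordinary double point, where we may take $g=x_1x_3-x_2^2+\sum_{j\geqslant 4}x_j^2$ and $D_0=x_1\,\partial/\partial x_2+2x_2\,\partial/\partial x_3$.\vspace{0.1cm}

{\bf Example 3.} For $m\geqslant 3$ the hypersurface $x_0x_1^{m-1}+x_2^m+\dots+x_M^m=0$ has just one singular point, of multiplicity $m-1$. Proposition 1 applies with $D_0=x_1\,\partial/\partial x_2$. So in no degree can ``ordinary'' be replaced by ``isolated'' in Theorem 1.\vspace{0.1cm}

Rigidity of affine cones is related to cylinders in \cite{KPZ}. The closest predecessor of Theorem 3 is the theorem of Cheltsov, Park and Won \cite{CPW} on cones over non-singular cubic surfaces, whose proof uses log canonical thresholds.

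Our argument is different and borrows several ideas. Passing to the leading part of a derivation is Makar-Limanov's technique, see \cite{CM}. Valuations are replaced by sets of arcs as in \cite{ELM}. The products of Euler classes in Sec. 7 are those of Givental's model of the loop space \cite{Giv}. Cobordism obstructions to fixed point data go back to Conner and Floyd \cite{CF}. The use of formal groups of large height in the presence of finite stabilizers is suggested by the role of Morava $K$-theory in \cite{AB}.\vspace{0.3cm}


{\bf 3. Start of the proof of Theorem 2.} From here to the end of Sec. 7, $S=\{F=0\}$ is admissible. Set $N=M+1$ and $\partial_j=\partial/\partial x_j$. We use two types of integer weights $(k_0,\dots,k_M)$ of the coordinates. Each comes with a form $q$, a positive integer $\delta$ and an open set $G\subset\CC^N$.\vspace{0.1cm}

(I) All weights equal $k\geqslant 1$. Here $q=F$, $\delta=mk$, and $G$ consists of the non-zero vectors that do not lie over $\Sing S$.\vspace{0.1cm}

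(II) The coordinates are adapted to a component $P$ of $\Sing S$. Those in $x_\parallel$ have weight $k$ and those in $x_\perp$ have weight $\kappa$, where $k>\kappa\geqslant 0$. Here
$$
q=q_P,\quad\delta=(m-\mu_P)k+\mu_P\kappa,\quad G=\{x_\parallel\neq 0,\ x_\perp\neq 0\}.
$$

{\bf Proposition 2.} {\it For both types, $q$ is the leading weighted form of $F$ and has weight $\delta$. The differential $dq$ has no zeros on $G$, and $q=0$ outside $G$. The element $q$ is prime in $\CC[x][1/x_0]$.}\vspace{0.1cm}

{\bf Proof.} The first two sentences follow from the definitions, Euler's formula and the inequalities $0<\mu_P<m$. For type (I) the last claim is the irreducibility of $F$. For type (II), $q=0$ is a non-singular ample divisor on a variety of dimension $M-1\geqslant 2$, so it is irreducible. Thus $q$ is irreducible if $\dim P>0$, and $q=x_0^{m-\mu}g_P(x_\perp)$ with $g_P$ irreducible if $P$ is a point. Q.E.D.\vspace{0.1cm}

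Let $\chi\colon\PP\setminus S\to\PP\setminus S'$ be an isomorphism. Comparing units and Picard groups, we see that $S'=\{F'=0\}$ is irreducible of degree $m$. As in \cite[Sec. 2]{BPS}, we lift $\chi$ to the irreducible non-singular affine hypersurfaces
$$
U=\{F=1\},\qquad U'=\{F'=1\}.
$$
Write $\chi=(\Phi_0:\dots:\Phi_M)$, where the forms $\Phi_j$ have no common factor. The form $F'(\Phi)$ has no zeros outside $S$, so after rescaling $\Phi$ it is a power of $F$. Then $\Phi$ maps $U$ to $U'$. Both are connected \'etale covers of degree $m$ of the complements, so $\Phi\colon U\to U'$ is an isomorphism.

Let $A=\CC[U]$. For $f\in A$, let $w(f)$ be the least degree of a polynomial in $\Phi_0,\dots,\Phi_M$ that represents $f$. The graded ring of this filtration is
$$
R'=\CC[y_0,\dots,y_M]/(F').
$$
It is a domain, so $w(fg)=w(f)+w(g)$. Non-constant functions have $w\geqslant 1$, and the units of $A$ are constant.

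We attach a system of weights to $w$. Let $k=\max_jw(x_j)$. The classes of the $x_j$ in $R'_k$ define a point of $\PP$ over the fraction field of $R'$. If this point is not in $\Sing S$, take the weights of type (I). If it lies in a component $P$, pass to adapted coordinates and take the weights of type (II), where $\kappa$ is the maximum of $w$ on the coordinates in $x_\perp$. In that case $k>\kappa\geqslant 1$.

In both cases $w(x_j)\leqslant k_j$. Let $\xi_j$ be the class of $x_j$ in $R'_{k_j}$. If a polynomial $H$ has weighted degree at most $d$, and $H_d$ is its component of weight $d$, then
\begin{equation}\label{lead}
w(H(x))\leqslant d,\quad\mbox{and the class of $H(x)$ in $R'_d$ is }H_d(\xi).
\end{equation}
Since $F(x)=1$ and $\delta>0$, we get $q(\xi)=0$. By construction $\xi$ is a point of $G$ over the fraction field of $R'$. By Proposition 2 we can fix an index $i$ with
$$
(\partial_iq)(\xi)\neq 0.
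$$
\vspace{0.1cm}

{\bf 4. The leading forms of the coordinates.} Rigidity is used through the following observation.\vspace{0.1cm}

{\bf Proposition 3.} {\it Assume that $R'$ is rigid. Let $\theta$ be a derivation of $A$ and $c$ an integer such that, for every $f\in A$, the sequence $w(\theta^nf)-nc$ is bounded from above. Then $w(\theta f)\leqslant w(f)+c$ for all $f\in A$.}\vspace{0.1cm}

{\bf Proof.} Let $\theta\neq 0$ and $c'=\max_jw(\theta\Phi_j)-1$. Then $\theta$ raises $w$ by at most $c'$ and induces a non-zero derivation $\bar\theta$ of $R'$ of degree $c'$. If $\bar f\in R'_d$ is the class of $f$, then $\bar\theta^n\bar f$ is the class of $\theta^nf$ in $R'_{d+nc'}$. For $c'>c$ this class vanishes when $n$ is large, so that $\bar\theta$ is locally nilpotent. Hence $c'\leqslant c$. Q.E.D.\vspace{0.1cm}

{\bf Proposition 4.} {\it If $R'$ is rigid, or if the condition {\rm (ii)} of Theorem 2 holds, then the elements $\xi_j$, $j\neq i$, are algebraically independent.}\vspace{0.1cm}

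{\bf Proof.} Let $R'$ be rigid. For $j\neq i$ the derivation
$$
\theta_j=(\partial_iF)\,\partial_j-(\partial_jF)\,\partial_i
$$
annihilates $F$, so it acts on $A$. It raises the weighted degree of polynomials by at most $c_j=\delta-k_i-k_j$. By (\ref{lead}), Proposition 3 applies with $c=c_j$. So $\theta_j$ induces a derivation $\bar\theta_j$ of $R'$ of degree $c_j$, and
$$
\bar\theta_j\xi_j=(\partial_iq)(\xi)\neq 0,\qquad\bar\theta_j\xi_n=0\quad(n\neq i,j).
$$
The differentials $d\xi_j$, $j\neq i$, are therefore linearly independent, which proves the claim.

Now assume (ii), and set $r=M+1-m\leqslant 0$. For $M$ functions $f_j\in A$, consider the Jacobian determinant of $F$ and the $f_j$ with respect to $x$. As an element of $A$, it is the ratio of $\bigwedge df_j$ to a nowhere vanishing $M$-form on $U$. So it agrees, up to a non-zero constant, with the determinant formed from $F'$ and the coordinates $y$.

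Apply this to the functions $x_j$, $j\neq i$. The first determinant is $\pm\partial_iF$, and $w(\partial_iF)=\delta-k_i$. To compute the second, write $x_j$ as a polynomial in $y$ of degree at most $k_j$. The determinant then has degree at most $\sum_{j\neq i}k_j-r$. Hence
\begin{equation}\label{jac}
r\leqslant k_0+\dots+k_M-\delta.
\end{equation}
If equality holds, the Jacobian of $F'$ and the $\xi_j$, $j\neq i$, is non-zero in $R'$, which gives the claim. The right hand side of (\ref{jac}) equals $rk$ for type (I) and
$$
r\kappa-(m-\mu_P-1-\dim P)(k-\kappa)
$$
for type (II). Both numbers are at most $r$, so equality does hold. Q.E.D.\vspace{0.1cm}

We now prove Theorem 2, granting Theorem 3. Proposition 4 applies in both cases of the theorem. We may assume that $\xi_0\neq 0$. Consider the homomorphism
$$
\CC[x][1/x_0]\to R'[1/\xi_0],\qquad x_j\mapsto\xi_j.
$$
Its kernel contains the prime element $q$, and its image has transcendence degree at least $M$. So the kernel is $(q)$.

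The homomorphism is also surjective. Indeed, let $0\neq f\in A$. Since $w(x_0)=k_0$, the rule (\ref{lead}) extends to $\CC[x][1/x_0]$. So every $H\in\CC[x][1/x_0]$ representing $f$ has weighted degree at least $w(f)$. Choose $H$ of the least weighted degree $d$. If $q$ divided $H_d$, then $H-(H_d/q)(F-1)$ would have a smaller degree. Thus $H_d(\xi)\neq 0$, and $H_d(\xi)$ is the leading form of $f$. We have obtained an isomorphism of graded rings
$$
R'[1/\xi_0]\cong\CC[x][1/x_0]/(q),\qquad\deg x_j=k_j.
$$

Suppose the weights have type (II). Setting $x_\perp=0$ gives a graded homomorphism $R'\to\CC[x_\parallel][1/x_0]$ with $\xi_0\mapsto x_0$. All degrees in the target are divisible by $k\geqslant 2$, so $R'_1$ maps to zero. But $R'_1$ generates $R'$, so $\xi_0$ maps to zero as well. This is a contradiction.

Hence the weights have type (I), and all degrees in $R'$ are divisible by $k$. So $k=1$. Comparing dimensions, we get the equality $\langle 1,x_0,\dots,x_M\rangle=\langle 1,\Phi_0,\dots,\Phi_M\rangle$ of subspaces of $A$. Each $\Phi_j$ is a non-constant eigenfunction for the scalar action of the $m$-th roots of unity on $U$. So it coincides on $U$ with a linear form, and $\chi$ is projective. Q.E.D.\vspace{0.3cm}


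{\bf 5. Loops on the affine cone.} We begin the proof of Theorem 3. Let $X=\{F=0\}\subset\CC^N$ and $R=\CC[X]$. Assume that $R$ has a non-zero locally nilpotent derivation $D$, with kernel $B$.

There is an element $s\in R$ with $b=Ds\in B\setminus\{0\}$, and then $R[1/b]=B[1/b][s]$ is a polynomial ring in $s$, see \cite[Chapter 1]{Fr}. Multiplying $s$ by an element of $B$, we may assume that $B[1/b]$ is regular. Then $X_b=X\cap\{b\neq 0\}$ is non-singular, so there is a vector $\nu\in R[1/b]^N$ with $\sum\nu_j\,\partial_jF=1$.

Choose algebraically independent elements $z_1,\dots,z_{M-1}\in B$, and lift them and $s$ to polynomials. Fix a point $p\in X_b$ so general that\vspace{0.1cm}

-- the differentials $dz_1,\dots,dz_{M-1},ds,dF$ are linearly independent at $p$;

-- $g_P(p_\perp)\neq 0$ for every isolated singular point $P$ of $S$, where $g_P$ is the equation of the tangent cone.\vspace{0.1cm}

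\noindent The second condition can be met because $\deg g_P<m$.

The map $(z,s)\colon X\to\CC^M$ has a holomorphic local inverse $\varphi(\zeta,\eta)$ at $p$. Since $R[1/b]=B[1/b][s]$, this inverse is a polynomial in $\eta$, whose coefficients are holomorphic for $\zeta$ near $z(p)$. Let $e\geqslant 1$ be its degree in $\eta$. The vector $\nu$, evaluated at $\varphi(\zeta,\eta)$, is a polynomial in $\eta$ too. For a new variable $c$ we have
\begin{equation}\label{taylor}
z_j(\varphi+c\nu)=\zeta_j+cH_j,\quad s(\varphi+c\nu)=\eta+cH_0,\quad F(\varphi+c\nu)=c+c^2H,
\end{equation}
where $H$ and the $H_j$ are polynomials in $\eta,c$ with coefficients holomorphic in $\zeta$. Fix an integer $L\geqslant 1$ which bounds the degrees in $\eta$ of $\nu$, $H$ and all $H_j$. Set $K=L+ed$, where $d$ is the largest of the degrees of the polynomials $F,s,z_j$.

Our space of loops is the vector space
$$
V=\Big\{\gamma(t)=\sum_{j=-K}^{e}\gamma_jt^j\ \Big|\ \gamma_j\in\CC^N\Big\}.
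$$
The degree of a Laurent series in $t^{-1}$ is the highest power of $t$ that occurs in it. The torus $T=\CC^*$ acts on $V$ by $\gamma(t)\mapsto\gamma(\lambda t)$. Its fixed points are the constant loops, which we identify with the points of $\CC^N$. Write $F(\gamma(t))=\sum F_j(\gamma)t^j$. The functions $F_j$ and the components of $\gamma_j$ have weight $j$. Consider the closed $T$-invariant sets
$$
Y=\{\gamma\in V\mid F_j(\gamma)=0\mbox{ for all }j\geqslant-L\},\qquad Y_0=\{\gamma\in Y\mid\deg\gamma\leqslant 0\},
$$
$$
Z=\{\gamma\in Y\mid\deg s(\gamma)\leqslant 1,\ \deg z_j(\gamma)\leqslant 0\mbox{ for all }j\}.
$$

{\bf Proposition 5.} {\it The sets $Y_0$ and $Z$ are non-singular at $p$. The weights of $T$ on the normal space to $Y_0$ at $p$ are $0,-1,\dots,-L$, each taken once, and $1,\dots,e$, each taken $N$ times. The weights for $Z$ are the same, except that the weight $1$ occurs $N-1$ times.}\vspace{0.1cm}

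{\bf Proof.} Inside $\{\deg\gamma\leqslant 0\}$ the set $Y_0$ is given by $F_0=\dots=F_{-L}=0$. The differential of $F_j$ at $p$ is $\gamma\mapsto dF(\gamma_j)$, where $dF$ is taken at $p$. This proves the claims about $Y_0$.

The equations of $Z$ show that its tangent space at $p$ is contained in
$$
W=\{\gamma\in V\mid\deg dz_j(\gamma)\leqslant 0,\ \deg ds(\gamma)\leqslant 1,\ \deg dF(\gamma)<-L\}.
$$
The space $V/W$ has the required weights. It remains to find a germ of a manifold in $Z$ with tangent space $W$.

Let $\zeta(t),\eta(t),c(t)$ be Laurent polynomials with exponents at least $-K$, close to the constants $z(p),s(p),0$, and such that
$$
\deg\zeta\leqslant 0,\qquad\deg\eta\leqslant 1,\qquad\deg c<-L.
$$
Substitute them into $\varphi+c\nu$, expanding the coefficients in Taylor series at the constant term of $\zeta$. We get a Laurent series $\hat\gamma$ in $t^{-1}$ of degree at most $e$. By (\ref{taylor}) and the choice of $L$,
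$$
\deg z_j(\hat\gamma)\leqslant 0,\qquad\deg s(\hat\gamma)\leqslant 1,\qquad\deg F(\hat\gamma)<-L.
$$
Deleting the terms of $\hat\gamma$ of degree less than $-K$ changes these three series only in degrees less than $ed-K=-L$. So the truncated series is a point of $Z$.

This defines a holomorphic map to $Z$ which sends $(z(p),s(p),0)$ to $p$. In the coordinates $(dz,ds,dF)$ its differential at that point is
$$
(\dot\zeta,\dot\eta,\dot c)\mapsto(\dot\zeta+\dot c\,dz(\nu(p)),\ \dot\eta+\dot c\,ds(\nu(p)),\ \dot c),
$$
which is an isomorphism onto $W$. Q.E.D.\vspace{0.1cm}

The derivation $D$ will not be used again. We will show that no closed $T$-invariant subset of $Y$ can have the local structure of $Z$ at $p$.\vspace{0.3cm}


{\bf 6. The cobordism class at a constant loop.} Let $\Omega_*$ denote algebraic cobordism of quasi-projective complex varieties, possibly reducible. We need the following results of Levine and Morel \cite[Chapters 3, 4 and Sec. 6.6]{LM}.\vspace{0.1cm}

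(C1) There are push-forwards for projective morphisms, pull-backs for smooth morphisms, Chern class operators, and fundamental classes of non-singular varieties. The cobordism of a point is the Lazard ring ${\mathbb L}$, and $\Omega_*(\PP^l)={\mathbb L}[u]/(u^{l+1})$, where $u=c_1({\cal O}(1))$. Moreover, $c_1({\cal O}(j))$ is the $j$-series $[j]=[j](u)$ of the universal formal group law.

(C2) For a closed subset $C'\subset C$, the sequence $\Omega_*(C')\to\Omega_*(C)\to\Omega_*(C\setminus C')\to 0$ is exact.

(C3) The pull-back to a torsor under a vector bundle is an isomorphism.

(C4) Let $f\colon Q'\to Q$ be a morphism of non-singular varieties and $C\subset Q$ a closed subset. There is a refined pull-back $f^!\colon\Omega_*(C)\to\Omega_*(f^{-1}C)$. It is ${\mathbb L}$-linear and functorial in $f$. It commutes with push-forwards, Chern classes and restrictions to open sets, and it is the usual pull-back if $f$ is smooth. If $f$ is a closed embedding, and both $C$ and the scheme $C'=C\cap Q'$ are non-singular, then
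$$
f^!\beta=c_{\rm top}\big(TQ/(TC+TQ')\big)\cdot\beta|_{C'}
$$
(the excess intersection formula).\vspace{0.1cm}

Fix an integer $h$ with $2^h\geqslant Ne$. For an integer $j\neq 0$, divisible by $2^a$ but not by $2^{a+1}$, set $n_j=2^{ha}$. Set also
$$
n(k)=n_1+\dots+n_k,\qquad n(0)=0,\qquad l=n(L)+Nn(e)-1.
$$
Over ${\mathbb F}_2$ there is a formal group law with $[2](u)=u^{2^h}$, namely the Honda law of height $h$, see \cite{Haz}. It defines a ring homomorphism
\begin{equation}\label{honda}
\Lambda={\mathbb L}[u]/(u^{l+1})\to{\mathbb F}_2[u]/(u^{l+1}),\qquad[j]\mapsto u^{n_j}\cdot(\mbox{a unit}).
\end{equation}

For a locally closed invariant subset $C$ of a representation of $T$, set
$$
\Omega(C)=\Omega_*\big((C\times(\CC^{l+1}\setminus\{0\}))/T\big),
$$
where $T$ acts on $\CC^{l+1}$ with weight 1. This is a $\Lambda$-module. The cobordism $\Omega$ of a fixed point is $\Lambda$, and the character of weight $j$ has first Chern class $[j]$. The properties (C2)--(C4) carry over to equivariant maps.

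Let $\Delta\subset\CC^N$ be an open subset of a line, such that $\Delta$ meets $X$ only at $p$, and transversally. Regard $\Delta$ as a set of constant loops, with the embedding $\iota\colon\Delta\to V$. Note that $F_0|_\Delta=F|_\Delta$. So for every closed invariant subset $C\subset\{F_0=0\}$ we have a $\Lambda$-linear map
$$
\rho=\iota^!\colon\Omega(C)\to\Omega(\{p\})=\Lambda.
$$
These maps are compatible with inclusions of such subsets.\vspace{0.1cm}

{\bf Proposition 6.} {\it {\rm (a)} If $p\notin C$, then $\rho(\Omega(C))=0$.

{\rm (b)} If $C$ is non-singular at $p$, with normal weights $0,j_1,\dots,j_a$, then $\rho(\Omega(C))$ is the ideal generated by $[j_1]\cdots[j_a]$.

{\rm (c)} Let $C=\Psi^{-1}(0)$, where $\Psi=(F_0,\psi_1,\dots,\psi_a)$ and the $\psi$'s are polynomials on $V$ of non-zero weights $j_1,\dots,j_a$. There is a class $\tau\in\Omega(C)$ with $\rho(\tau)=[j_1]\cdots[j_a]$, which restricts to the fundamental class on the open subset of $C$ where $\Psi$ is a submersion.}\vspace{0.1cm}

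{\bf Proof.} In (a) the map factors through the cobordism of the empty set.

In (b) we restrict to an invariant neighbourhood of $p$ in which $C$ is non-singular. The scheme $C\cap\Delta$ is the reduced point $p$, and the excess bundle has weights $j_1,\dots,j_a$. So $\rho(\beta)=[j_1]\cdots[j_a]\cdot\beta|_p$. By (C2), some $\beta\in\Omega(C)$ is the fundamental class near $p$, and for it $\beta|_p=1$.

In (c) take $\tau=\Psi^!(1)$, where $1\in\Omega(\{0\})$. The functions $\psi_1,\dots,\psi_a$ vanish on constant loops. So $\Psi\circ\iota$ is the map $F\colon\Delta\to\CC$, followed by the inclusion of the first coordinate axis into $\CC^{a+1}$. The pull-back of $1$ to that axis is $[j_1]\cdots[j_a]$ by the excess formula. The map $F|_\Delta$ is \'etale at its only zero $p$, so the claim follows from (C4). Q.E.D.\vspace{0.1cm}

Let $\bar\rho$ be the composition of $\rho$ with (\ref{honda}). Since $n_1=1$ and $n_{-j}=n_j$, Propositions 5 and 6(b) and the choice of $l$ give
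\begin{equation}\label{values}
\bar\rho(\Omega(Y_0))=0,\qquad\bar\rho(\Omega(Z))\ni u^l\neq 0.
\end{equation}
\vspace{0.1cm}

{\bf 7. Exclusion of the derivation.} Since $Z\subset Y$, the next claim contradicts (\ref{values}) and so proves Theorem 3.\vspace{0.1cm}

{\bf Proposition 7.} {\it We have $\bar\rho(\Omega(Y))=0$.}\vspace{0.1cm}

{\bf Proof.} We divide $V$ into invariant strata, listed in a definite order. The first stratum is $\{\deg\gamma\leqslant 0\}$. Then, for $k=1,\dots,e$ in turn, we list the loops of degree $k$ as follows. For each component $P$ of $\Sing S$, in adapted coordinates, take
$$
\Sigma^P_{k,-}=\{\deg\gamma_\parallel=k,\ \deg\gamma_\perp<0\},
$$
followed by
$$
\Sigma^P_{k,\kappa}=\{\deg\gamma_\parallel=k,\ \deg\gamma_\perp=\kappa\},\qquad\kappa=0,\dots,k-1.
$$
After all of these, take the set $\Sigma_k$ of the remaining loops of degree $k$. These are the loops whose leading coefficient does not lie over $\Sing S$.

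The strata are disjoint, because the subspaces $P$ are. The union of any initial segment of the list is closed. Let $Y_0\subset Y_1\subset\dots\subset Y$ be the intersections of these unions with $Y$. We show by induction that $\bar\rho(\Omega(Y_a))=0$. For $a=0$ this is (\ref{values}). Let $\Sigma$ be the stratum with $Y_a\setminus Y_{a-1}=Y\cap\Sigma$.\vspace{0.1cm}

{\it Step 1: strata that stay away from $p$.} Suppose that $p$ is not in the closure $C$ of $Y\cap\Sigma$. By (C2), the group $\Omega(Y_a)$ is generated by the images of $\Omega(C)$ and $\Omega(Y_{a-1})$. So Proposition 6(a) gives the induction step.

This applies to $\Sigma^P_{k,-}$, since $p_\perp\neq 0$. It also applies to $\Sigma^P_{k,0}$ when $P$ is a point. Indeed, on that stratum the coefficient of $t^{(m-\mu_P)k}$ in $F(\gamma)$ is a non-zero multiple of $g_P((\gamma_0)_\perp)$. So the latter function vanishes on $C$, whereas $g_P(p_\perp)\neq 0$.\vspace{0.1cm}

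{\it Step 2: a generator for each of the other strata.} Every other stratum corresponds to a system of weights $(k_0,\dots,k_M)$ from Sec. 3, of type (I) for $\Sigma_k$ and of type (II) for $\Sigma^P_{k,\kappa}$. We use its data $q,\delta,G$. The closure $\overline\Sigma$ is the linear space of loops whose $j$-th coordinate has degree at most $k_j$, for all $j$.

For $\gamma\in\overline\Sigma$, let $v_i\in\CC^N$ be the vector whose $j$-th entry is the coefficient of $t^{k_j-i}$ in the $j$-th coordinate of $\gamma$. Then $\Sigma=\{v_0\in G\}$. Since $\delta+L\leqslant me+L\leqslant K$, the entries of $v_0,\dots,v_{\delta+L}$ are part of a coordinate system on $\overline\Sigma$. By Proposition 2, on $\overline\Sigma$ we have $F_j=0$ for $j>\delta$, $F_\delta=q(v_0)$, and
\begin{equation}\label{triang}
F_{\delta-i}=dq_{v_0}(v_i)+(\mbox{a polynomial in }v_0,\dots,v_{i-1}),\qquad 1\leqslant i\leqslant\delta+L.
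\end{equation}
Omit the top equation and set
$$
C=\{\gamma\in\overline\Sigma\mid F_j(\gamma)=0\mbox{ for }-L\leqslant j<\delta\}.
$$
Then $Y\cap\overline\Sigma\subset C\subset\{F_0=0\}$. As $q$ vanishes outside $G$, the omitted equation holds on $\overline\Sigma\setminus\Sigma$. Hence $C\setminus\Sigma\subset Y_{a-1}$. So the closed set $Y^+=Y_{a-1}\cup C$ contains $Y_a$, and $Y^+\setminus Y_{a-1}=C\cap\Sigma$.

The differential $dq$ has no zeros on $G$. So by (\ref{triang}) the map $v_0\colon C\cap\Sigma\to G$ is a tower of equivariant torsors under vector bundles, and $G$ is open in a representation of $T$. By (C2) and (C3), the $\Lambda$-module $\Omega(C\cap\Sigma)$ is generated by the fundamental class.

Let $\Psi$ consist of the functions $F_j$, $-L\leqslant j<\delta$, and of the coordinates on $V$ whose vanishing defines $\overline\Sigma$. All of them except $F_0$ have non-zero weights, because $k_j\geqslant 0$. By (\ref{triang}), $\Psi$ is a submersion along $C\cap\Sigma$. Let $\tau\in\Omega(C)$ be the class given by Proposition 6(c). By (C2), the module $\Omega(Y^+)$ is generated by $\tau$ and the image of $\Omega(Y_{a-1})$. It is therefore enough to show that $\bar\rho(\tau)=0$.\vspace{0.1cm}

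{\it Step 3: the vanishing of $\bar\rho(\tau)$.} By Proposition 6(c) and (\ref{honda}), the element $\bar\rho(\tau)$ is divisible by $u$ to the power
$$
n(L)+n(\delta-1)+\sum_{j=0}^M\big(n(e)-n(k_j)\big)=l+1+n(\delta-1)-\sum_{j=0}^Mn(k_j).
$$
So we have to prove that
\begin{equation}\label{ineq}
n(\delta-1)\geqslant n(k_0)+\dots+n(k_M).
\end{equation}

Let $1\leqslant b\leqslant e$ and $2^c\leqslant b<2^{c+1}$. Any $2b$ consecutive positive integers include a multiple of $2^{c+1}$. Hence for every $i\geqslant 0$
\begin{equation}\label{block}
n(i+2b)-n(i)\geqslant 2^{h(c+1)}\geqslant Ne\,2^{hc}\geqslant Nn(b).
\end{equation}

For type (I), and for type (II) with $\dim P>0$, admissibility gives $\delta\geqslant 3k$. Then $n(\delta-1)\geqslant n(2k)\geqslant Nn(k)$, which implies (\ref{ineq}).

There remains type (II), where $P$ is a point and $\kappa\geqslant 1$. As $\mu_P\leqslant m-1$ and $m\geqslant 4$, we have
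$$
\delta-1-k=(m-\mu_P-1)k+\mu_P\kappa-1\geqslant(m-1)\kappa-1\geqslant 2\kappa.
$$
By (\ref{block}), $n(\delta-1)\geqslant n(k)+Nn(\kappa)$. The right hand side of (\ref{ineq}) is $n(k)+Mn(\kappa)$, so (\ref{ineq}) holds again. Q.E.D.\vspace{0.1cm}

Theorem 3, and with it Theorem 2, is proved.\vspace{0.1cm}

{\bf Remark 1.} For a cubic with an ordinary double point the inequality (\ref{ineq}) fails at $k=2$, $\kappa=1$, where $\delta=4$. This agrees with Example 2.\vspace{0.3cm}


{\bf 8. Projective automorphisms of $S$.} Let $S$ be as in Theorem 1. Its singularities are isolated and $M\geqslant 3$, so it is irreducible. If $S$ is a cone or $m\leqslant 3$, then it is one of the hypersurfaces of Example 2, and its complement has a non-projective automorphism. Otherwise $S$ is admissible, and Theorem 2 gives $\Aut(\PP\setminus S)=\Aut(\PP)_S$.

Suppose this group is infinite. Then the stabilizer of $F$ in ${\rm GL}_N(\CC)$ contains an additive or a multiplicative one-parameter subgroup. An additive one would act non-trivially on the cone $X$, contrary to Theorem 3.

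So in suitable coordinates $F$ has weight zero for some integer weights $\lambda_j$ of the $x_j$, where $\lambda_0=\max|\lambda_j|>0$. No monomial $x_0^{m-1}x_j$ has weight zero, so $(1:0:\dots:0)$ is a singular point of $S$. Let $\mu$ be its multiplicity and $g(x_1,\dots,x_M)$ the equation of its tangent cone. The form $g$ has weight $-(m-\mu)\lambda_0$, whence
$$
\sum_{j=1}^M\Big(\lambda_j+\frac{m-\mu}{\mu}\lambda_0\Big)x_j\,\partial_jg=0.
$$
If $\mu\geqslant 3$, the derivatives $\partial_jg$ form a regular sequence of forms of degree at least 2. They have no linear syzygies, so all the coefficients in this sum vanish. If $\mu=2$, every $x_j$, $j\geqslant 1$, occurs in some monomial $x_ix_j$ of $g$. Then $\lambda_i+\lambda_j=-(m-2)\lambda_0\leqslant-2\lambda_0$, so $\lambda_j=-\lambda_0$.

In both cases $\lambda_1=\dots=\lambda_M<0$. So all monomials of $F$ have the same degree in $x_0$, that is, $F=x_0^{m-\mu}g$. This contradicts irreducibility, and the group is finite.

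Finally, let $F=x_0g+f$, where $g$ and $f$ are general forms in $x_1,\dots,x_M$ of degrees $m-1\geqslant 3$ and $m$. By Bertini's theorem, $o=(1:0:\dots:0)$ is the only singular point of $S$, and it is ordinary. An element of $\Aut(\PP)_S$ fixes $o$. So it induces a projective automorphism of $\Gamma=\{g=0\}\subset\PP^{M-1}$, which preserves the divisor $\{f=0\}$ on $\Gamma$.

The projective automorphisms of $\Gamma$ form a finite group \cite{MM}. This group acts faithfully on the very ample system $|{\cal O}_\Gamma(m)|$, so a general member of the system has trivial stabilizer. Our automorphism therefore has the form
$$
(x_0:x_1:\dots:x_M)\mapsto(cx_0+\ell:x_1:\dots:x_M),
$$
where $\ell$ is a linear form in $x_1,\dots,x_M$. As in \cite[Sec. 6]{P18}, the invariance of $S$ gives $(c-1)f=\ell g$. Since $g$ does not divide $f$, we get $c=1$ and $\ell=0$. Theorem 1 is proved.

\begin{thebibliography}{99}

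\bibitem{P18} Pukhlikov A.~V., Automorphisms of certain affine complements in projective space. Sbornik: Mathematics {\bf 209} (2018), No. 2, 276--289; arXiv:1704.00018.

\bibitem{P24} Pukhlikov A.~V., Affine complements in the projective space with the trivial group of automorphisms. arXiv:2404.06215.

\bibitem{CDP} Cheltsov I., Dubouloz A. and Park J., Super-rigid affine Fano varieties. Compos. Math. {\bf 154} (2018), No. 11, 2462--2484.

\bibitem{BPS} Blanc J., Poloni P.-M. and Van Santen I., Complements of hypersurfaces in projective spaces. J. \'Ec. polytech. Math. {\bf 11} (2024), 733--768.

\bibitem{KPZ} Kishimoto T., Prokhorov Yu. and Zaidenberg M., ${\mathbb G}_a$-actions on affine cones. Transform. Groups {\bf 18} (2013), No. 4, 1137--1153.

\bibitem{CPW} Cheltsov I., Park J. and Won J., Affine cones over smooth cubic surfaces. J. Eur. Math. Soc. {\bf 18} (2016), No. 7, 1537--1564.

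\bibitem{CM} Crachiola A. and Maubach S., Rigid rings and Makar-Limanov techniques. arXiv:1005.4949.

\bibitem{ELM} Ein L., Lazarsfeld R. and Musta\c{t}\u{a} M., Contact loci in arc spaces. Compos. Math. {\bf 140} (2004), No. 5, 1229--1244.

\bibitem{Giv} Givental A.~B., Homological geometry I. Projective hypersurfaces. Selecta Math. (N.S.) {\bf 1} (1995), No. 2, 325--345.

\bibitem{CF} Conner P.~E. and Floyd E.~E., Differentiable Periodic Maps. Springer, 1964.

\bibitem{AB} Abouzaid M. and Blumberg A.~J., Arnold conjecture and Morava K-theory. arXiv:2103.01507.

\bibitem{Fr} Freudenburg G., Algebraic Theory of Locally Nilpotent Derivations. Second edition, Springer, 2017.

\bibitem{LM} Levine M. and Morel F., Algebraic Cobordism. Springer Monographs in Mathematics, Springer, 2007.

\bibitem{Haz} Hazewinkel M., Formal Groups and Applications. Academic Press, 1978.

\bibitem{MM} Matsumura H. and Monsky P., On the automorphisms of hypersurfaces. J. Math. Kyoto Univ. {\bf 3} (1964), 347--361.

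\end{thebibliography}

\end{document}
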